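\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,enumerate,mathrsfs}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\P{\mathbb P}
\def\A{\mathcal A}
\def\D{\mathscr D}
\def\J{\mathscr J}
\def\St{\mathcal S}
\def\one{\mathbf 1}
\def\eps{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}
\title{Lattice walks in orthants with infinite group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the generating function of a lattice walk with small steps in the orthant $\N_0^d$ is not D-finite if the group of the walk is infinite. This holds in every dimension $d\geq2$ and for arbitrary nonnegative weights, provided that the steps do not lie in a half-space and the walk can move away from the boundary. We treat the orthant as a polycylindrical end, attach to each face a family of walks of lower dimension, and follow the residue of the generating function through the corresponding corners in order of increasing codimension.
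\end{abstract}

\subjclass[2020]{Primary: 05A15; Secondary: 60G50, 14E07, 20F55}
\keywords{Lattice walks, D-finite functions, group of a walk, polycylindrical ends, reflection groups}

\maketitle

\section{Introduction}

\noindent
The subject of this paper is the enumeration of lattice walks that take their steps in $\{-1,0,1\}^d$ and are confined to the orthant $\N_0^d$. We ask when the generating function of such walks is D-finite, i.e., satisfies a linear differential equation with polynomial coefficients in each of its variables.

In the quadrant the answer is given by a group of birational transformations that goes back to Malyshev (see \cite{FIM}). Bousquet-M\'elou and Mishna \cite{BMM} conjectured that the generating function is D-finite exactly when this group is finite. The harder half, that an infinite group rules out D-finiteness, was proved by Kurkova and Raschel \cite{KR} for steps that do not lie in a half-plane, and in \cite{MR,MM} for the remaining models. It was refined in \cite{BRS,DHRS} and extended to weighted walks in \cite{DER}. Outside the half-plane case, these proofs rely either on the uniformization of an elliptic curve or on an explicit formula for a critical exponent.

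Bostan, Bousquet-M\'elou, Kauers, and Melczer \cite{BBKM} began the classification in the octant and raised the corresponding question there. The octant has about eleven million unweighted models, and computations find a finite group for only a few thousand of them \cite{BKY,KW}. Neither of the planar tools is available in general. The elliptic curve becomes a surface, and the critical exponent is determined by the first Dirichlet eigenvalue of a spherical triangle \cite{DW}, whose arithmetic nature is unknown as a rule. To our knowledge, non-D-finiteness has been established for $d\geq3$ only in special families, which reduce to the quadrant or for which that eigenvalue can be computed \cite{DHW,BPRT}. Gohier, Humbert, and Raschel \cite{GHR} related the group to a linear reflection group in every dimension and derived criteria for it to be infinite.

Our approach is modelled on Krainer's treatment of elliptic boundary problems on manifolds with polycylindrical ends \cite{Kr}. There each face at infinity carries a conormal symbol. This is a boundary problem of the same kind in which a cylindrical direction has been traded for a parameter, and the analysis proceeds by induction on the codimension. An orthant is a discrete polycylindrical end, and its conormal symbols are walks in orthants of lower dimension whose weights depend on parameters. We use this organizing idea, but not the pseudodifferential calculus of \cite{Kr}.

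The paper has two further sections. Section \ref{sec-walks} introduces these \emph{normal models} and contains the main result, Theorem \ref{main}: \emph{in every dimension, a walk whose steps do not lie in a half-space, and which can move away from the boundary, has a finite group if its generating function is D-finite.} The proof studies the residue $H$ of the generating function at the zero set of the kernel. It is a positive function on a chamber with corners, and the faces of that chamber contribute as follows:
\begin{itemize}
\item Across a wall, $H$ continues as an odd function of the corresponding generator of the group.
\item Around a corner of codimension two, $H$ becomes periodic. D-finiteness forces the period to be independent of all parameters, and hence rational.
\item At the vertex, D-finiteness forces the linearized group to be finite, and every element that is tangent to the identity to preserve the walls.
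\end{itemize}
An induction over the corner strata then shows that such an element is trivial. All this is carried out in Section \ref{sec-corners}.

Several ingredients have precedents. The function $H$ is the harmonic function used in \cite{IL} to describe the Martin boundary in the quadrant. The rotation number of Section \ref{subsec-edges} is a ratio of periods that is central in \cite{FIM,KR}, and its piecewise linear limit is the ultradiscrete QRT map of \cite{No}. The linearization of the group is taken from \cite{BRS,BPRT,GHR}. Section \ref{subsec-rigid} uses logarithmic forms with prescribed corner residues, as in \cite{BD}, and imitates the classical proof that varieties of general type have finitely many automorphisms.

Three limitations should be noted. We do not treat steps that lie in a half-space. The theorem concerns the complete generating function, which records length and endpoint, and not its specializations. Finally, we make no claim about the converse, which is in doubt for $d=3$ (cf.~\cite{BBKM,BPRT}).

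\section{Orthant walks and their normal models}\label{sec-walks}

\subsection{The group of a walk}

\begin{definition}
A \emph{model} in dimension $d\geq2$ is a family of weights $w_s\geq0$, $s\in\{-1,0,1\}^d$. Its set of steps is $\St=\{s;\;w_s>0\}$, and its step polynomial is $S(x)=\sum_sw_sx^s$. The model is \emph{nonsingular} if $0$ is an interior point of the convex hull of $\St$, i.e., if $\St$ lies in no closed linear half-space.

A walk is a finite sequence in $\Z^d$ with increments in $\St$, and its weight is the product of the weights of the increments. A point $a\in\N_0^d$ is \emph{admissible} if for every $r$ some walk in $\N_0^d$ leads from $a$ to a point whose coordinates are all at least $r$. The generating function is
$$
Q(x,t)=\sum_{n\geq0}\sum_{m\in\N_0^d}q_n(m)\,x^mt^n,
$$
where $q_n(m)$ is the total weight of the walks in $\N_0^d$ from $a$ to $m$ with $n$ steps.
\end{definition}

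We fix a nonsingular model and an admissible point $a$. If every step occurs in some orthant walk from the origin, as is assumed in the classification \cite{BBKM}, then $a=0$ is admissible. Indeed, each coordinate is then positive at the end of some walk, and walks from the origin can be concatenated.

\begin{definition}
Write $S=A_i^-x_i^{-1}+A_i^0+A_i^+x_i$ with coefficients that do not depend on $x_i$. Let $\varphi_i$ be the birational involution that replaces $x_i$ by $A_i^-/(A_i^+x_i)$ and keeps the other variables. The \emph{group of the walk} is $G=\langle\varphi_1,\ldots,\varphi_d\rangle$.
\end{definition}

We put $x_i=e^{\xi_i}$ and use the same letter for a function of $x$ and the corresponding function of $\xi\in\R^d$. The function $\log S$ is proper on $\R^d$ and has positive definite Hessian. Its gradient
$$
v=(v_1,\ldots,v_d)=\nabla\log S
$$
is an analytic diffeomorphism of $\R^d$ onto the interior of the convex hull of $\St$. Replacing $w_s$ by $w_sb^s/S(b)$, $b\in\R_+^d$, only rescales $Q$ and its variables and conjugates $G$. We may therefore assume that $S$ takes its minimum at $\xi=0$, and that the minimum is $1$. The \emph{mirrors}, the \emph{chamber}, and its open \emph{faces} are
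$$
M_i=\{v_i=0\},\qquad C=\{v_1,\ldots,v_d>0\},\qquad
C_I=\{v_i=0\ (i\in I),\ v_j>0\ (j\notin I)\},
$$
where $I\subset\{1,\ldots,d\}$. They are connected, being convex in the coordinates $v$.

Each $\varphi_i$ is an analytic diffeomorphism of $\R^d$ with fixed point set $M_i$. It satisfies
\begin{equation}\label{invariance}
S\circ\varphi_i=S,\qquad v_i\circ\varphi_i=-v_i,\qquad \varphi_i^*\Theta=-\Theta,\quad\text{where }\Theta=d\xi_1\wedge\ldots\wedge d\xi_d.
\end{equation}
In particular, $G$ fixes $0$. Let $(\cdot,\cdot)_B$ be the scalar product given by the Hessian $B$ of $S$ at $0$, and let $e_1,\ldots,e_d$ be the standard basis. Then $d\varphi_i(0)$ is the $B$-orthogonal reflection with root $e_i$. We denote by $W$ the group generated by these reflections and by $K$ the kernel of the linearization $G\to W$. The angles $\gamma_{ij}\in(0,\pi)$ are defined by
$$
(e_i,e_j)_B=-|e_i|_B|e_j|_B\cos\gamma_{ij},\qquad i\neq j.
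$$
An analytic map $k$ with $k^N=\mathrm{id}$ that is tangent to the identity at a fixed point equals the identity near that point, because the local diffeomorphism $\sum_{n<N}k^n$ is invariant under $k$. Thus $K$ is torsion free.

\subsection{Normal models and the survival function}

An \emph{exit walk} is a walk from $a$ whose last point is its only point outside $\N_0^d$. Its \emph{type} is the smallest $j$ for which the $j$-th coordinate of the last point is $-1$. Let $\one=(1,\ldots,1)$, and let $F_j(x,t)$ be $x^{\one}$ times the generating function of the exit walks of type $j$. This is a power series with nonnegative coefficients that does not involve $x_j$. Appending one step to a walk gives the kernel equation
\begin{equation}\label{kernel}
x^{\one}\bigl(1-tS(x)\bigr)Q(x,t)=R(x)-\sum_{j=1}^dF_j(x,t),\qquad R(x)=x^{a+\one}.
\end{equation}

For $\xi\in\R^d$ let $\Prob_\xi$ be the law of the random walk from $a$ that takes the step $s$ with probability $w_sx^s/S(x)$. Its drift is $v(\xi)$. Let $\tau$ be its exit time from $\N_0^d$. Then
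$$
f_j(\xi):=F_j\bigl(x,1/S(x)\bigr)=R(\xi)\Prob_\xi(\tau<\infty,\text{ exit of type }j),
$$
and $f_j\circ\varphi_j=f_j$.

\begin{definition}
The \emph{survival function} is
$$
H(\xi)=R(\xi)-\sum_{j=1}^df_j(\xi)=R(\xi)\Prob_\xi(\tau=\infty),\qquad\xi\in\R^d.
$$
\end{definition}

We have $0\leq H\leq R$. Moreover $H=0$ outside $C$, since a coordinate with nonpositive drift almost surely reaches $-1$.

\begin{lemma}\label{lower}
$H$ is positive on $C$. There are $c,N>0$ such that $H(\xi)\geq c\,(\min_jv_j(\xi))^N$ for all $\xi\in C$ with $|\xi|\leq1$.
\end{lemma}
\begin{proof}
Let $\xi\in C$ range over a bounded set, and let $\delta=\min_jv_j(\xi)\in(0,1)$. For a random step $s$, the expectation of $e^{-\delta s_j}$ is at most $1-\delta v_j+\delta^2\leq1$. By optional stopping, a walk that starts with all coordinates $\geq r$ leaves the orthant with probability at most $de^{-\delta r}$. This is at most $1/2$ if $r\geq\delta^{-1}\log2d$.

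The steps are bounded and their covariances are uniformly nondegenerate. By the invariance principle for triangular arrays there are $r_0,\kappa>0$, independent of $\xi$, with the following property for $r\geq r_0$. With probability at least $\kappa$, all coordinates of the centered walk from $0$ stay above $-r/2$ for $\lceil r^2\rceil$ steps and end above $r$. The drift is positive in each coordinate. So from distance $\geq r$ to the walls, the walk reaches distance $\geq2r$ inside the orthant with probability at least $\kappa$.

As $a$ is admissible, distance $r_0$ is reached with a probability that is bounded below. It remains to double the distance $O(1+\log\delta^{-1})$ times.
\end{proof}

\begin{lemma}\label{tube}
If $v_j(\xi)\neq0$, then $F_j$ converges on an open polydisc that contains the point $(e^\xi,1/S(\xi))$. The function $f_j$ extends holomorphically to the set of all $\xi+i\eta$ with $|\eta|<|v_j(\xi)|/(2\sqrt d)$, and there $|f_j(\xi+i\eta)|\leq \mathrm{const}\cdot R(\xi)v_j(\xi)^{-2}$.
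\end{lemma}
\begin{proof}
If the walk exits at time $n$ with type $j$, then a sum of $n$ independent variables with values in $[-1,1]$ and mean $v_j$ equals $-a_j-1$. By Hoeffding's inequality this has probability at most
$$
2\exp\bigl(-(nv_j+a_j+1)^2/2n\bigr)\leq2e^{a_j+1}e^{-nv_j^2/2}.
$$
The coefficient of $t^n$ in $F_j$ is a polynomial of degree $O(n)$ with nonnegative coefficients, so the first assertion follows. For $\eta$ as stated we have
$$
|S(\xi+i\eta)|/S(\xi)\geq1-d|\eta|^2/2\geq e^{-v_j^2/4}.
$$
Hence the $n$-th term of $f_j(\xi+i\eta)$ is $O(R(\xi)e^{-nv_j^2/4})$, and we sum over $n$.
\end{proof}

For $I\subset\{1,\ldots,d\}$, the \emph{normal model} $N_I$ is the family of models in dimension $|I|$ obtained by regarding the $x_j$, $j\notin I$, as parameters in $S$. It describes the walk far from the walls with index $j\notin I$, and its group is generated by the $\varphi_i$, $i\in I$. The next proposition says that near $C_I$ the function $H$ satisfies the equation of $N_I$ with an analytic source term. For a unit vector $p\in\R^d$ we write
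$$
\Gamma_\eps(p)=\bigl\{\zeta\in\C^d\setminus0;\;\bigl|\zeta/|\zeta|-p\bigr|<\eps\bigr\}.
$$

\begin{proposition}\label{normal}
For every $I$ we have $H+\sum_{i\in I}f_i=R_I$, where $R_I=R-\sum_{j\notin I}f_j$ is analytic near $C_I$. In particular:
\begin{enumerate}[i)]
\item $H$ is analytic on $C$.
\item $H_i:=H-H\circ\varphi_i$ is analytic near $C_{\{i\}}$. It equals $H$ where $v_i>0$, and $H_i\circ\varphi_i=-H_i$.
\item Let $p$ be a unit vector with $(p,e_i)_B=0$ and $(p,e_j)_B>0$ for $j\neq i$. For some $\eps_0>0$ the function $H_i$ is holomorphic and $O(|\zeta|^{-2})$ near the vertex of $\Gamma_{\eps_0}(p)$.
\end{enumerate}
\end{proposition}
\begin{proof}
The first assertion follows from Lemma \ref{tube}, and i) is the case $I=\emptyset$. Since $f_i\circ\varphi_i=f_i$, we have $H_i=R_{\{i\}}-R_{\{i\}}\circ\varphi_i$. As $\varphi_i$ fixes $C_{\{i\}}$ pointwise, ii) follows from \eqref{invariance}.

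Near the vertex of a narrow cone around $p$ we have $v_j(\operatorname{Re}\zeta)\geq c|\zeta|$ for $j\neq i$. By Lemma \ref{tube}, $R_{\{i\}}$ is holomorphic and $O(|\zeta|^{-2})$ there. The same holds for $R_{\{i\}}\circ\varphi_i$ in a narrower cone, because $d\varphi_i(0)p=p$.
\end{proof}

\subsection{D-finite generating functions}

A power series, or an analytic function on a connected open set, is \emph{D-finite} if its partial derivatives of all orders span a finite dimensional space over the field of rational functions. Equivalently, it satisfies in each variable a nontrivial linear ordinary differential equation whose coefficients are polynomials in all variables (cf.~\cite{Li}). For functions on subsets of $\R^d$ this always refers to the variables $x$.

\begin{theorem}\label{main}
Consider a nonsingular model in dimension $d\geq2$ with an admissible starting point. Each of the following statements implies the next.
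\begin{enumerate}[a)]
\item The generating function $Q(x,t)$ is D-finite.
\item The survival function $H$ is D-finite on $C$.
\item The group $G$ is finite, and linearization is an isomorphism $G\cong W$.
\end{enumerate}
In particular, $Q$ is not D-finite if $G$ is infinite.
\end{theorem}
\begin{proof}
Assume a). By \eqref{kernel} the series $F=\sum_jF_j$ is D-finite. By Lemma \ref{tube} it converges near $(e^\xi,1/S(\xi))$ for $\xi\in C$. The chain rule shows that $\tilde F(x,u)=F(x,u+1/S(x))$ is D-finite near $u=0$. For each $i$ choose a differential equation for $\tilde F$ in $x_i$ whose polynomial coefficients are not all divisible by $u$. Putting $u=0$ gives a nontrivial equation for $\tilde F(x,0)=R-H$. This proves b).

Assume b); we apply the results of Section \ref{sec-corners}. If $d=2$, then $G$ is finite by Proposition \ref{edges}, and the torsion free subgroup $K$ is trivial. Let $d\geq3$. The group $W$ is finite by Proposition \ref{Wfinite}. By Proposition \ref{vertex} every $k\in K$ preserves each mirror and each of its two sides. So $k$ is the identity by Proposition \ref{rigid}, and $G\cong W$.
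\end{proof}

\begin{remark}
Condition c) is often easy to refute. For instance, let
$$
S=x_1+x_2+x_3+\frac1{x_1x_2}+\frac1{x_2x_3}+\frac1{x_3x_1},\qquad a=0.
$$
The minimum is attained at $x_1=x_2=x_3=2^{1/3}$, and the Hessian there gives $\cos\gamma_{12}=-1/4$. As $2\cos\gamma_{12}$ is not an algebraic integer, $\gamma_{12}/\pi$ is irrational. Hence $W$ is infinite and $Q$ is not D-finite. The theorem applies equally to models with $W$ finite and $K\neq1$.
\end{remark}

\section{The survival function near the corners of the chamber}\label{sec-corners}

In Sections \ref{subsec-walls}--\ref{subsec-vertex} we assume that $H$ is D-finite on $C$. We proceed in order of increasing codimension:
\begin{itemize}
\item Section \ref{subsec-walls} uses the walls to show that the differential system of $H$ is $G$-invariant and that the real branches of $H$ are bounded.
\item Section \ref{subsec-edges} treats the corners of codimension two and proves that $W$ is finite.
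\item Section \ref{subsec-vertex} shows, by an analysis at the vertex, that $K$ preserves the mirrors.
\item Section \ref{subsec-rigid} proves that only the identity preserves all mirrors and their sides. This part does not use D-finiteness.
\end{itemize}

\subsection{Continuation across the walls}\label{subsec-walls}

Let $\D$ be the ring of differential operators with coefficients in $\C(x)$, and let $\J\subset\D$ be the annihilator of $H|_C$. It has finite codimension $\rho$ over $\C(x)$. By a \emph{solution} we mean an analytic function on a connected open subset of $\R^d$ that is annihilated by $\J$. Analytic continuations of solutions are solutions.

\begin{lemma}\label{system}
There is a nonzero polynomial $\Delta(x)$, with zero set $Z\subset\R^d$, such that the following holds.
\begin{enumerate}[i)]
\item The solutions on a connected open set form a complex vector space of dimension at most $\rho$.
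\item If $U$ is open, convex, and disjoint from $Z$, then every germ of a solution at a point of $U$ extends to $U$.
\item If $f$ is a solution and $g\in G$, then $f\circ g$ is a solution.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a basis $L_1=1,L_2,\ldots,L_\rho$ of $\D/\J$. For a solution $f$, the vector $(L_1f,\ldots,L_\rho f)$ satisfies a fixed integrable first order linear system with rational coefficients. Let $\Delta$ be a common denominator of these coefficients and of those of the $L_l$. Then i) and ii) follow from the theorem of Frobenius.

For $L\in\D$ define $L'\in\D$ by $L'f=(L(f\circ\varphi_i))\circ\varphi_i$. If $L\in\J$, then $LH_i=0$ near $C_{\{i\}}$ by Proposition \ref{normal}. Hence $L'H_i=-(LH_i)\circ\varphi_i=0$, and so $L'\in\J$. This proves iii) for the generators of $G$.
\end{proof}

We write $\Delta_0$ for the nonzero homogeneous term of lowest degree in the Taylor series of $\Delta(e^\xi)$ at $\xi=0$.

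\begin{lemma}\label{bounded}
Let $f$ be analytic on an open convex set $U\subset\R^d$. Suppose that, for some $g\in G$, we have $f=H\circ g$ on a nonempty open subset of $U\cap g^{-1}(C)$. Then
$$
|f(\xi)|\leq\max\{R(\eta);\;S(\eta)=S(\xi)\},\qquad\xi\in U.
$$
\end{lemma}
\begin{proof}
The union $E$ of all sets $g'(M_i\cap M_j)$, where $g'\in G$ and $i\neq j$, is a countable union of submanifolds of codimension two. Choose $\xi_0\notin E$ in the given open subset. For almost every $\xi\in U$ the segment from $\xi_0$ to $\xi$ misses $E$, and by continuity it suffices to consider such $\xi$. Since $f(\xi_0)\neq0$, the function $f$ has finitely many zeros on the segment.

We move along the segment. The identity $f=H\circ g$ persists near the moving point as long as $g$ maps that point into $C$. At the first point $\xi'$ where this fails, $g\xi'$ lies in an open wall $C_{\{i\}}$, because $\xi'\notin E$. Near $\xi'$ we then have $f=H_i\circ g$, so $\xi'$ is a zero of $f$. Just after $\xi'$ the function $f$ is nonzero. There either $g$ maps the point into $C$ and $f=H\circ g$, or $\varphi_ig$ does and $f=-H\circ\varphi_ig$.

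Each repetition of this step uses up a zero of $f$, so we arrive at $\xi$ after finitely many of them. Thus $f(\xi)=0$, or $|f(\xi)|=H(g'\xi)\leq R(g'\xi)$ for some $g'\in G$. Finally, $S(g'\xi)=S(\xi)$.
\end{proof}

\subsection{Corners of codimension two}\label{subsec-edges}

\begin{proposition}\label{edges}
For $i\neq j$ the element $\varphi_i\varphi_j$ has finite order. If $H$ extends analytically from $C$ to a neighborhood of some point of $C_{\{i,j\}}$, then $\gamma_{ij}=\pi/m$ for an integer $m\geq2$.
\end{proposition}
\begin{proof}
Let $(i,j)=(1,2)$ and write $\xi=(\xi',\xi'')$ with $\xi'\in\R^2$. We work with the normal model $N_{\{1,2\}}$. For $\lambda=(\xi'',c)$ in the connected open set
$$
\Lambda=\{(\xi'',c);\;c>\min\nolimits_{\xi'}S(\xi',\xi'')\},
$$
the curve $O_\lambda=\{\xi';\;S(\xi',\xi'')=c\}$ is an analytic oval with positive curvature. Parametrize it by the time of the Hamiltonian flow of $S(\cdot,\xi'')$, divided by the period. This gives a coordinate $\omega\in\R/\Z$. We place $\omega=0$ at the point where $v_1=0$ and $v_2>0$, and we orient the oval so that $v_1>0$ for small $\omega>0$. The map $(\omega,\lambda)\mapsto\xi$ is an analytic local diffeomorphism from $\R\times\Lambda$ onto $\R^d\setminus(M_1\cap M_2)$.

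The arc on which $v_1,v_2>0$ is given by $0<\omega<\theta(\lambda)$, with $\theta$ analytic on $\Lambda$. By \eqref{invariance} both involutions reverse the flow. Therefore
\begin{equation}\label{dihedral}
\varphi_1:\omega\mapsto-\omega,\qquad\varphi_2:\omega\mapsto2\theta(\lambda)-\omega.
\end{equation}

We first show that $\theta$ is constant. Choose a ball $\Lambda_0\subset\Lambda$ of parameters whose ovals are so close to a point of $C_{\{1,2\}}$ that $v_l>0$ on them for all $l\geq3$. By Proposition \ref{normal} and \eqref{dihedral}, $H$ continues from $0<\omega<\theta$ to an analytic function $h(\omega,\lambda)$ on $\R\times\Lambda_0$ that is odd about $\omega=0$ and about $\omega=\theta$. Hence
$$
h(\omega,\lambda)=\sum_{n\geq1}b_n(\lambda)\sin\bigl(\pi n\omega/\theta(\lambda)\bigr),
$$
and $b_1>0$ because $H>0$ on $C$. The translates $h(\omega+n,\lambda)$, $n\in\Z$, regarded as functions of $\xi$ near one point, are all solutions. By Lemma \ref{system} there is a nonzero polynomial $P(z)=\sum_np_nz^n$ with \emph{constant} coefficients such that $\sum_np_nh(\omega+n,\lambda)=0$ on $\R\times\Lambda_0$. The coefficient of $e^{i\pi\omega/\theta}$ in this identity gives
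\begin{equation}\label{root}
P\bigl(e^{i\pi/\theta(\lambda)}\bigr)=0,\qquad\lambda\in\Lambda_0.
\end{equation}
So $\theta$ takes only countably many values on $\Lambda_0$. Being analytic, it is constant on $\Lambda$.

Next we show that $\theta$ is rational. Fix $\xi''$ and let $c\to\infty$. Uniformly in $\xi'\in\R^2$,
$$
\log S=\ell(\xi')+O(1),\qquad\varphi_l(\xi')=\psi_l(\xi')+O(1)\quad(l=1,2).
$$
Here $\ell(\xi')=\max_{s\in\St}(s_1\xi_1+s_2\xi_2)$ is positive for $\xi'\neq0$, and
$$
\psi_1(\xi')=\Bigl(-\xi_1+\max_{s\in\St,\,s_1=-1}s_2\xi_2-\max_{s\in\St,\,s_1=1}s_2\xi_2,\ \xi_2\Bigr).
$$
The map $\psi_2$ is defined symmetrically. The $\psi_l$ are positively homogeneous, piecewise linear involutions that preserve $\ell$ and $\Z^2$. A level set of $\ell$ contains only finitely many lattice points. So the homeomorphism that $\psi_2\psi_1$ induces on the circle of rays has a periodic point, and its rotation number is rational.

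For large $c$, radial projection identifies $O_\lambda$ with this circle, and the maps $\varphi_2\varphi_1|_{O_\lambda}$ converge uniformly to that homeomorphism. By \eqref{dihedral} they all have the rotation number $\pm2\theta$. Since the rotation number is continuous under uniform convergence, $\theta$ is rational. By \eqref{dihedral} again, $\varphi_2\varphi_1$ has finite order.

Now let $\xi''=0$ and $c\downarrow1$. After rescaling, the ovals converge to a $B$-circle in the span of $e_1$ and $e_2$, and $2\pi\omega$ converges to the angle on this circle. The arc $v_1,v_2>0$ converges to the arc on which $(\xi,e_1)_B,(\xi,e_2)_B>0$. Thus $2\pi\theta=\gamma_{12}$. If $H$ extends analytically near a point of $C_{\{1,2\}}$, we choose the ovals of $\Lambda_0$ in that neighborhood. Then $h$ has period $1$, so \eqref{root} holds with $P(z)=z-1$. This means that $\gamma_{12}=2\pi\theta=\pi/m$ for an integer $m$, and $m\geq2$ because $\gamma_{12}<\pi$.
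\end{proof}

The following fact is known (cf.~\cite{BH}); we include its short proof.

\begin{lemma}\label{dense}
Let $V$ be a Euclidean space, and let $W'\subset O(V)$ be an infinite irreducible group generated by reflections. Then the closure of $W'$ contains $SO(V)$.
\end{lemma}
\begin{proof}
The Lie algebra $\mathfrak g\subset\mathfrak{so}(V)=\Lambda^2V$ of the closure contains some $\Xi\neq0$. The roots span $V$, so some reflection $\sigma\in W'$ has a root $\alpha$ with $\Xi\alpha\neq0$. The element $\Xi-\sigma\Xi\sigma\in\mathfrak g$ is a nonzero multiple of $\alpha\wedge\Xi\alpha$. Hence a subspace $U$ of maximal dimension with $\mathfrak{so}(U)\subset\mathfrak g$ has $\dim U\geq2$.

For any reflection $\sigma\in W'$ there is then a vector $u\neq0$ in $U\cap\sigma U$. The algebra $\mathfrak g$ contains $u\wedge y$ for all $y\in U+\sigma U$, and these elements generate $\mathfrak{so}(U+\sigma U)$. By maximality $\sigma U=U$, and by irreducibility $U=V$.
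\end{proof}

\begin{proposition}\label{Wfinite}
The group $W$ is finite.
\end{proposition}
\begin{proof}
Join $i$ and $j$ by an edge if $\gamma_{ij}\neq\pi/2$. Then $W$ is the product of groups $W_I$, one for each connected component $I$ of this graph. The group $W_I$ acts irreducibly on $V_I=\operatorname{span}\{e_i;\;i\in I\}$ and trivially on its orthogonal complement.

Suppose that some $W_I$ is infinite. By Proposition \ref{edges} we have $|I|\geq3$. A Coxeter group with positive definite cosine matrix is finite \cite[Theorem 6.4]{Hu}. So there are $i,j\in I$ for which $\gamma_{ij}$ is not of the form $\pi/m$.

We claim that $g(C_{\{i,j\}})\subset Z$ for all $g\in G$. Suppose that $g\xi\notin Z$ for some $\xi\in C_{\{i,j\}}$. Choose a neighborhood $U$ of $\xi$ such that $U\cap C$ is connected and $g(U)$ lies in a ball disjoint from $Z$. By Lemma \ref{system} the solution $H\circ g^{-1}$ extends from $g(U\cap C)$ to this ball. Then $H$ extends to $U$, contrary to Proposition \ref{edges}.

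The tangent cone of $C_{\{i,j\}}$ at $0$ has nonempty interior in $\{e_i,e_j\}^\perp$. By the claim, $\Delta_0$ vanishes on $w(\{e_i,e_j\}^\perp)$ for all $w\in W$. By Lemma \ref{dense} it therefore vanishes on the orthogonal complement of every two-dimensional subspace of $V_I$. As $\dim V_I\geq3$, these complements cover $\R^d$. This contradicts $\Delta_0\neq0$.
\end{proof}

\subsection{The vertex}\label{subsec-vertex}

\begin{proposition}\label{vertex}
Every $k\in K$ maps each mirror $M_i$, and each of the two sets $\{\pm v_i>0\}$, onto itself.
\end{proposition}
\begin{proof}
Fix $i$, and let $p$ and $\eps_0$ be as in Proposition \ref{normal}\,iii), with $\eps_0$ small. Let $\A_m$ be the space of germs at the vertex of functions that are holomorphic and $O(|\zeta|^m)$ near the vertex of $\Gamma_\eps(p)$, for every $\eps<\eps_0$. Since $k(\zeta)=\zeta+O(|\zeta|^2)$, the operator $Tf=f\circ k$ is an automorphism of $\A_m$. Cauchy's estimates give
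\begin{equation}\label{gain}
(T-1)\A_m\subset\A_{m+1}.
\end{equation}
Let $V\subset\A_{-2}$ be the span of the germs $T^nH_i$, $n\in\Z$. Any finitely many of them are solutions on a common truncated real cone. Hence $\dim V\leq\rho$ by Lemma \ref{system}.

Choose a real unit vector $p'$ close to $p$ with $(p',e_j)_B>0$ for all $j$ and $\Delta_0(p')\neq0$. A sufficiently narrow and short truncated real cone $U$ around $p'$ is convex and disjoint from $Z$. By Lemma \ref{system} every element of $V$ continues to $U$, and this embeds $V$ into the solutions on $U$. The continuation of $T^nH_i$ agrees with $H\circ k^n$ near the points $rp'$ for small $r>0$, and $k^n$ maps these points into $C$. By Lemma \ref{bounded} the continuations are bounded on $U$, uniformly in $n$.

As $V$ is finite dimensional and spanned by the $T^nH_i$, the powers of $T$ are bounded on $V$. So $T|_V$ is diagonalizable, and $(T-1)V=(T-1)^mV$ for all $m\geq1$. Together with \eqref{gain} this shows that
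$$
H_i\circ k-H_i\in\bigcap_m\A_m.
$$

The function $H_i$ vanishes on $M_i$. Hence $H_i(k\xi)=O(|\xi|^m)$ for every $m$ as $\xi\to0$ in $M_i\cap\Gamma_{\eps_0/2}(p)$. On the other hand, let $\eta\in\Gamma_{\eps_0}(p)$ be real and small, with $\eta\notin M_i$. One of the points $\eta$, $\varphi_i\eta$ lies in $C$. At that point $H$ equals $|H_i(\eta)|$, the $i$-th component of $v$ is $|v_i(\eta)|=O(|\eta|)$, and the other components are at least $c|\eta|$. Lemma \ref{lower} therefore gives $|H_i(\eta)|\geq c'|v_i(\eta)|^N$.

Taking $\eta=k\xi$, we find that the analytic function $v_i\circ k$ on $M_i$ vanishes to infinite order at $0$ along an open cone of directions. Its Taylor series is thus zero, and it vanishes on the connected manifold $M_i$. The same applies to $k^{-1}$, so $k(M_i)=M_i$. The two components of $\R^d\setminus M_i$ are not interchanged, because $dk(0)$ is the identity.
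\end{proof}

\subsection{Rigidity of the corner}\label{subsec-rigid}

We use the following consequence of Deligne's theory \cite[\S3.2]{De}.

\begin{lemma}\label{deligne}
Let $X$ be a smooth complex projective variety of dimension $n$, and let $D=D_1+\ldots+D_n$ be a simple normal crossing divisor with smooth components $D_j$. Let $p^+\neq p^-$ be points of $D_1\cap\ldots\cap D_n$ that lie, for each $j$, on the same component of the curve $\bigcap_{l\neq j}D_l$. Then there is a form in $H^0(X,\Omega_X^n(\log D))$ whose iterated residues at $p^\pm$ are $\pm1$.
\end{lemma}
\begin{proof}
The weight spectral sequence of $X\setminus D$ degenerates at $E_2$. So the iterated residue identifies $\operatorname{Gr}^W_{2n}H^n(X\setminus D,\C)$ with the kernel of the Gysin map
$$
H^0(D_1\cap\ldots\cap D_n)\to\bigoplus_jH^2\Bigl(\bigcap_{l\neq j}D_l\Bigr).
$$
This kernel contains $[p^+]-[p^-]$. The graded piece is of type $(n,n)$, and therefore $F^nH^n(X\setminus D,\C)=H^0(X,\Omega^n_X(\log D))$ maps onto it.
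\end{proof}

\begin{proposition}\label{rigid}
Let $d\geq3$. If $k\in G$ maps each $M_i$ and each set $\{v_i>0\}$ onto itself, then $k$ is the identity.
\end{proposition}
\begin{proof}
We show that $k$ is the identity on $O=\{\xi\in\R^d;\;S(\xi)=c\}$ for all but finitely many $c>1$. The Gauss map $v/|v|$ is a diffeomorphism of $O$ onto the unit sphere, and it takes the sets $O\cap M_j$ to the coordinate equators. In particular, $O\cap\bigcap_{j\neq i}M_j$ consists of two points $p_i^\pm$, distinguished by the sign of $v_i$. Both are fixed by $k$.

\smallskip
\emph{Step 1: a holomorphic volume form.} Let $\mathcal X$ be a smooth projective compactification of $(\C^*)^d$ on which $S$ is a morphism to $\P^1$. We claim that $\Theta=\bigwedge_jdx_j/x_j$ has poles only over $S=\infty$.

Let $E$ be a polar prime divisor of $\Theta$. Not all $x_j$ are units along $E$. After a monomial change of coordinates we may assume that $\ord_Ex_1>0$ and $\ord_Ex_j=0$ for $j\geq2$. The residue of $\Theta$ along $E$ is then a multiple of $\bigwedge_{j\geq2}dx_j/x_j$. It is nonzero, so $x_2,\ldots,x_d$ are algebraically independent on $E$. Since the model is nonsingular, $S$ contains a negative power of $x_1$. The coefficient of the lowest power does not vanish on $E$, and so $S$ has a pole along $E$. This proves the claim.

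Let $c>1$ be a regular value of $S$ on $\mathcal X$, and let $X$ be the component of the fibre over $c$ that contains $O$. It has dimension $n=d-1$, and $O$ is Zariski dense in it. By the claim, the Leray form $\Omega=\Theta/dS$ is holomorphic on $X$, and it has no zeros near $O$. The map $k$ induces a birational self-map of $X$ that is biholomorphic near $O$, with $k^*\Omega=\pm\Omega$.

\smallskip
\emph{Step 2: functions with poles on the mirrors.} As $d\geq3$, the sphere $O\cap M_j$ is connected. It lies in a single component $D_j$ of the zero divisor of $v_j$ on $X$. Near $O$ we have $D_j=\{v_j=0\}$, and these divisors are smooth and cross normally there. We blow up $X$ away from $O$ so that the strict transforms of the $D_j$ form a simple normal crossing divisor with smooth components \cite{Sz}, and we keep the notation. The form $\Omega$ remains holomorphic.

For $j\neq i$, the points $p_i^\pm$ lie on the circle $O\cap\bigcap_{l\neq i,j}M_l$. Lemma \ref{deligne} therefore gives an $n$-form $\Omega_i$ that has at most simple poles along the $D_j$ with $j\neq i$, no other poles, and nonzero residues at $p_i^\pm$. Put $u_i=\Omega_i/\Omega\in\C(X)$. Near $O$ we have
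\begin{equation}\label{ui}
u_i=\frac{v_i\tilde u_i}{v_1\cdots v_d},\qquad\tilde u_i\text{ holomorphic},\quad\tilde u_i(p_i^\pm)\neq0.
\end{equation}

\smallskip
\emph{Step 3: the functions $y_j=u_j/u_1$, $2\leq j\leq d$, are algebraically independent.} Near $p=p_1^+$ the functions $v_2,\ldots,v_d$ are coordinates on $X$. By \eqref{ui}, $y_j$ is holomorphic there and vanishes on $\{v_j=0\}$. It does not vanish identically on the $v_j$-axis. Indeed, the real part of this axis is an arc of a circle in $O$ through $p_j^+$, and $v_j\tilde u_j$ is analytic on that circle and nonzero at $p_j^+$.

For $\emptyset\neq J\subset\{2,\ldots,d\}$ let $X_J$ be the germ at $p$ of the coordinate subspace spanned by the axes with index in $J$. We prove by induction on $|J|$ that the $y_j$, $j\in J$, are algebraically independent on $X_J$. For $|J|=1$ this has just been shown. Let $|J|\geq2$, and suppose that a nonzero polynomial $P$ gives a relation on $X_J$. We may take $P$ irreducible. Pick $j\in J$ and restrict the relation to $X_{J\setminus\{j\}}$, where $y_j=0$. By the induction hypothesis $P$ is divisible by its $j$-th variable, so it is a constant multiple of that variable. Then $y_j=0$ on $X_J$, a contradiction.

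\smallskip
\emph{Step 4: the span $V$ of all $u_i\circ k^m$, $1\leq i\leq d$, $m\in\Z$, is finite dimensional.} Let $x'=(x_1,\ldots,x_n)$ and
$$
\delta(x')=(x_1\cdots x_n)^2\bigl((c-A_d^0)^2-4A_d^+A_d^-\bigr).
$$
This polynomial has degree at most $4$ in each variable. On $X$ the second factor equals $(x_d\partial_{x_d}S)^2$. Hence $\C(X)=\C(x')(\sqrt\delta)$ and $\Omega^{\otimes2}=(dx')^{\otimes2}/\delta$. The right side is a rational bicanonical form on $(\P^1)^n$ that has no zeros.

Let $Y$ be the normalization of $(\P^1)^n$ in $\C(X)$, and let $E$ be a prime divisor of $Y$. Then $\ord_E\Omega\leq0$. This is clear if $E$ is unramified. If $E$ is ramified, the bicanonical form has odd order, hence order at most $-1$, along the image of $E$, and so $2\ord_E\Omega\leq-2+2=0$.

Since $k^*\Omega=\pm\Omega$, the form $\Omega$ also has order $\leq0$ along the divisorial valuation $f\mapsto\ord_E(f\circ k^m)$. A holomorphic $n$-form on the smooth variety $X$ vanishes along every exceptional divisor over $X$. Thus this valuation is $\ord_{E'}$ for a prime divisor $E'$ of $X$, and $\ord_{E'}\Omega=0$. It follows that
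$$
\ord_E(u_i\circ k^m)=\ord_{E'}\Omega_i.
$$
This number is at least $-1$, and it is nonnegative unless $E'$ is one of the $D_j$. As $k$ preserves $D_j$, the case $E'=D_j$ occurs only if $\ord_E=\ord_{D_j}$. So on the normal projective variety $Y$, the elements of $V$ have at most simple poles along at most $d$ fixed prime divisors, and no other poles. This proves $\dim V<\infty$.

\smallskip
\emph{Step 5: conclusion.} By \eqref{ui} and the hypothesis on $k$, the product $v_1\cdots v_du$ is analytic on $O$ for every $u\in V$. Hence $\int_O|u|^{1/2}|\Omega|$ is finite. This expression is continuous and homogeneous on $V$, positive for $u\neq0$, and invariant under $T:u\mapsto u\circ k$. The powers of $T$ are therefore bounded, and $T$ is diagonalizable with eigenvalues of modulus one.

In the coordinates $v_2,\ldots,v_d$ at $p$ we have $v_j\circ k=\mu_jv_j(1+O(|v_2|+\ldots+|v_d|))$. Here $\mu_j>0$, because $k$ preserves the sides of the mirrors. Let $u$ be an eigenvector of $T$, and consider a monomial of lowest degree in its Laurent expansion at $p$. Its coefficient shows that the eigenvalue is a product of integer powers of the $\mu_j$. The eigenvalue is thus positive, and hence equal to $1$.

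Consequently $T$ is the identity, and $k$ fixes $y_2,\ldots,y_d$. By Step 3 these functions generate a subfield over which $\C(X)$ is finite, so $k$ has finite order on $X$. It follows that all $\mu_j=1$. A map of finite order that is tangent to the identity at $p$ is the identity near $p$, and so $k$ is the identity on $O$. The ovaloids $O$ considered here are dense in $\R^d$, which proves the proposition.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BKY}
A.~Bacher, M.~Kauers, and R.~Yatchak, \emph{Continued classification of 3D lattice walks in the positive octant}, Proceedings of FPSAC 2016.

\bibitem{BH}
Y.~Benoist and P.~de la Harpe, \emph{Adh\'erence de Zariski des groupes de Coxeter}, Compos. Math. \textbf{140} (2004), 1357--1366.

\bibitem{BPRT}
B.~Bogosel, V.~Perrollaz, K.~Raschel, and A.~Trotignon, \emph{3D positive lattice walks and spherical triangles}, J. Combin. Theory Ser.~A \textbf{172} (2020), 105189.

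\bibitem{BBKM}
A.~Bostan, M.~Bousquet-M\'elou, M.~Kauers, and S.~Melczer, \emph{On 3-dimensional lattice walks confined to the positive octant}, Ann. Comb. \textbf{20} (2016), 661--704.

\bibitem{BRS}
A.~Bostan, K.~Raschel, and B.~Salvy, \emph{Non-D-finite excursions in the quarter plane}, J. Combin. Theory Ser.~A \textbf{121} (2014), 45--63.

\bibitem{BMM}
M.~Bousquet-M\'elou and M.~Mishna, \emph{Walks with small steps in the quarter plane}, Contemp. Math. \textbf{520} (2010), 1--39.

\bibitem{BD}
F.~Brown and C.~Dupont, \emph{Positive geometries and canonical forms via mixed Hodge theory}, preprint 2025.

\bibitem{De}
P.~Deligne, \emph{Th\'eorie de Hodge, II}, Publ. Math. IH\'ES \textbf{40} (1971), 5--57.

\bibitem{DW}
D.~Denisov and V.~Wachtel, \emph{Random walks in cones}, Ann. Probab. \textbf{43} (2015), 992--1044.

\bibitem{DER}
T.~Dreyfus, A.~Elvey Price, and K.~Raschel, \emph{Enumeration of weighted quadrant walks: criteria for algebraicity and D-finiteness}, preprint 2024.

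\bibitem{DHRS}
T.~Dreyfus, C.~Hardouin, J.~Roques, and M.~Singer, \emph{On the nature of the generating series of walks in the quarter plane}, Invent. Math. \textbf{213} (2018), 139--203.

\bibitem{DHW}
D.~Du, Q.-H.~Hou, and R.-H.~Wang, \emph{Infinite orders and non-D-finite property of 3-dimensional lattice walks}, Electron. J. Combin. \textbf{23} (2016), no.~3, P3.38.

\bibitem{FIM}
G.~Fayolle, R.~Iasnogorodski, and V.~Malyshev, \emph{Random walks in the quarter-plane}, Springer-Verlag, Berlin, 1999.

\bibitem{GHR}
L.~Gohier, E.~Humbert, and K.~Raschel, \emph{Enumeration of walks in multidimensional orthants and reflection groups}, preprint 2025.

\bibitem{Hu}
J.~Humphreys, \emph{Reflection groups and Coxeter groups}, Cambridge University Press, 1990.

\bibitem{IL}
I.~Ignatiouk-Robert and C.~Loree, \emph{Martin boundary of a killed random walk on a quadrant}, Ann. Probab. \textbf{38} (2010), 1106--1142.

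\bibitem{KW}
M.~Kauers and R.-H.~Wang, \emph{Lattice walks in the octant with infinite associated groups}, Electron. Notes Discrete Math. \textbf{61} (2017), 703--709.

\bibitem{Kr}
T.~Krainer, \emph{Elliptic boundary problems on manifolds with polycylindrical ends}, J. Funct. Anal. \textbf{244} (2007), 351--386 (math/0508516 at arXiv.org).

\bibitem{KR}
I.~Kurkova and K.~Raschel, \emph{On the functions counting walks with small steps in the quarter plane}, Publ. Math. IH\'ES \textbf{116} (2012), 69--114.

\bibitem{Li}
L.~Lipshitz, \emph{D-finite power series}, J. Algebra \textbf{122} (1989), 353--373.

\bibitem{MM}
S.~Melczer and M.~Mishna, \emph{Singularity analysis via the iterated kernel method}, Combin. Probab. Comput. \textbf{23} (2014), 861--888.

\bibitem{MR}
M.~Mishna and A.~Rechnitzer, \emph{Two non-holonomic lattice walks in the quarter plane}, Theoret. Comput. Sci. \textbf{410} (2009), 3616--3630.

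\bibitem{No}
A.~Nobe, \emph{Ultradiscrete QRT maps and tropical elliptic curves}, J. Phys.~A \textbf{41} (2008), 125205.

\bibitem{Sz}
E.~Szab\'o, \emph{Divisorial log terminal singularities}, J. Math. Sci. Univ. Tokyo \textbf{1} (1994), 631--639.

\end{thebibliography}
\end{document}
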